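\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\crad}{\operatorname{crad}}
\newcommand{\SLE}{\mathrm{SLE}_6}
\newcommand{\CLE}{\mathrm{CLE}_6}

\title{Backbone, frontier and all other arm measures\\ for critical planar percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
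\maketitle

\begin{abstract}
Call a site of critical percolation on the triangular grid $\sigma$-important if disjoint macroscopic arms with colour sequence $\sigma$ start next to it. For every $\sigma$ with at most four arms, we show that the counting measure on these sites, multiplied by a pure power of the mesh, converges at a polynomial rate to a conformally covariant measure that is a function of the scaling limit. This is the whole range in which the arm exponent is less than~2. It extends the pivotal, cluster and interface measures of Garban, Pete and Schramm to the backbone, the frontier and all remaining cases.

The normalization comes from the asymptotics $\kappa n^{-\xi}(1+O(n^{-c}))$, which we prove for the arm probability of every colour sequence, including one arm and monochromatic arms. The two main tools are a regeneration argument based on Menger's theorem and a polynomial rate of convergence of the full loop ensemble to $\CLE$.
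\end{abstract}

\tableofcontents

\section{Introduction}

Many of the fractals of critical planar percolation are described by arms. Fix a cyclic sequence $\sigma$ of the colours ``open'' and ``closed'', and consider the sites next to which there start disjoint macroscopic paths with these colours. The short sequences give the following special points:

\smallskip
\noindent 1) {\bf one arm}: the macroscopic clusters;

\noindent 2) {\bf two arms}: the interfaces if the colours differ, and the backbone if they agree;

\noindent 3) {\bf three arms}: the frontiers of clusters if both colours occur, and their triconnected parts otherwise;

\noindent 4) {\bf four arms}: the pivotal points if the colours alternate, and three further types up to exchanging the colours.
\smallskip

For site percolation on the triangular grid, the arms reach distance $n$ with probability $n^{-\xi_\sigma+o(1)}$. The exponent is $5/48$ for one arm \cite{LSW1} and $(k^2-1)/12$ for $k$ arms not all of the same colour \cite{SW}. For $k\ge2$ arms of the same colour it lies strictly between $(k^2-1)/12$ and $((k+1)^2-1)/12$ \cite{BN}; see \cite{NQSZ,Cai} for its value. So $\xi_\sigma<2$ exactly when $|\sigma|\le4$, and the list above contains all the cases in which one can hope for a diffuse limit of the counting measure. We construct the limit in all these cases.

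\subsection{Earlier work}

Garban, Pete and Schramm \cite{GPS} proved that the counting measures on clusters, interfaces and pivotal points converge to conformally covariant functions of the scaling limit. Their measures were later identified with Minkowski contents by Holden, Li and Sun \cite{HLS} and by Miller and Yuan \cite{MY}. The proof in \cite{GPS} couples conditioned configurations along interfaces or open circuits. It does not cover two neighbouring arms of the same colour; for the frontier, \cite[Section 5.4]{GPS} gives only hints. It provides no rate, and it normalizes by an arm probability whose size was known only up to a factor $n^{o(1)}$.

Removing this factor is Problem 3.1 of Schramm \cite{Sch}. Du, Gao, Li and Zhuang \cite{DGLZ} solved it for half-plane arms and for polychromatic arms, using the rate of convergence of one exploration path due to Binder and Richards \cite{BR}. For the alternating events with two to five arms they obtain $\kappa n^{-\xi}(1+o(1))$, and they obtain a power-law error for certain variants. They list the one-arm and monochromatic events as open. One chordal path does not describe these events, and no coupling was available for monochromatic arms. As far as we know, even up-to-constants estimates were missing in both cases. For other models, pure-power normalizations appear in two recent preprints, on Voronoi pivotals \cite{OAI1} and on FK interfaces \cite{OAI2}.

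\subsection{Results and methods}

Let $D$ be a bounded Jordan domain, and let $\omega_\eta$ be critical site percolation of mesh $\eta$ in $D$, with open boundary condition. Its interface loops $\Gamma_\eta$ converge to a nested $\CLE$, denoted by $\Gamma$ \cite{Sm,CN}. Let $U$ be a Jordan domain with $\overline U\subset D$. A site is {\bf $\sigma$-important for $U$} if its neighbours are joined to $\partial U$ by disjoint arms with colours $\sigma$. Writing $\xi=\xi_\sigma$, we set
\[
\mu^U_\eta:=\eta^{2-\xi}\sum_{x\ \sigma\text{-important for }U}\delta_x .
\]
For four alternating arms, restricting $\mu_\eta^U$ to a smaller domain gives the annulus version of the pivotal measure in \cite[Section 4]{GPS}, up to normalization. Below, $\crad$ is the conformal radius and $\kappa_\sigma$ is the constant of Theorem~\ref{t.arms}.

\begin{theorem}[{\bf Limit measures, with a rate}]\label{t.measure}
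Let $|\sigma|\le4$. There is a locally finite measure $\mu^U$ on $U$, which is a measurable function of $\Gamma$, such that in any coupling with $\Gamma_\eta\to\Gamma$ in probability,
\[
\mu^U_\eta(\phi)\longrightarrow\mu^U(\phi)\quad\text{in }L^1,\qquad\text{for all }\phi\in C_c(U).
\]
Its mean is $\frac2{\sqrt3}\kappa_\sigma\crad(z,U)^{-\xi}\,dz$. If $D$ is the unit disc and $\partial U$ is a Lipschitz curve, there is a coupling in which
\[
\E\big|\mu^U_\eta(\phi)-\mu^U(\phi)\big|\le C(\sigma,U,\phi)\,\eta^{c}
\]
for every Lipschitz $\phi\in C_c(U)$, where $c>0$ depends only on $\sigma$.
\end{theorem}

\begin{theorem}[{\bf Conformal covariance}]\label{t.cov}
Let $|\sigma|\le4$ and let $f:D\to\widetilde D$ be a conformal map between bounded Jordan domains. Almost surely, for all Borel sets $B\subset U$,
\[
\mu^{f(U)}\big(f(\Gamma)\big)(f(B))=\int_B|f'|^{2-\xi}\,d\mu^U(\Gamma).
\]
\end{theorem}

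Let $\alpha^\eta_\sigma(r,R)$ be the probability that $\sigma$-arms cross the annulus of radii $r$ and $R$ around a site. The value $r=0$ means that they start from the neighbours of that site.

\begin{theorem}[{\bf Sharp asymptotics for all arm events}]\label{t.arms}
For every $\sigma$ with $|\sigma|\le6$ there are $\kappa_\sigma,c>0$ such that
\[
\alpha^\eta_\sigma(0,1)=\kappa_\sigma\,\eta^{\xi_\sigma}\big(1+O(\eta^c)\big).
\]
For longer sequences the same holds for $\alpha_\sigma^\eta(r\eta,1)$, with any sufficiently large fixed $r$.
\end{theorem}

Thus the one-arm probability is $\kappa n^{-5/48}(1+O(n^{-c}))$, and the cluster measure of \cite{GPS} can be normalized by $\eta^{91/48}$. Combined with \cite[Section 5.2]{GPS}, this shows that two sites at distance $n$ are connected with probability asymptotic to a constant times $n^{-5/24}$. For $|\sigma|\ge5$ the expected number of $\sigma$-important sites in a compact subset of $U$ stays bounded, so the range in Theorem~\ref{t.measure} cannot be enlarged.

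The quantitative input is the following. The distance $d$ between loop collections is recalled in Subsection~\ref{ss.loops}.

\begin{theorem}[{\bf Rate of convergence to $\CLE$}]\label{t.rate}
There are absolute constants $c,C>0$ such that, in the unit disc $\D$, one can couple $\Gamma_\eta$ and $\Gamma$ with
\[
\P\big[d(\Gamma_\eta,\Gamma)>C\eta^c\big]\le C\eta^c .
\]
\end{theorem}

We do not optimize the exponents $c$, and we do not identify the new measures with Minkowski contents. We treat only the triangular grid, and only arms whose landing points on $\partial U$ are unrestricted.

We now describe the ideas. An annulus that is conditioned to have $\sigma$-arms rarely has an extra arm. If it has none, Menger's theorem gives $|\sigma|$ sites through which all arms must pass, and the arm event splits at these sites. This replaces the faces of \cite{GPS} and the circuits of Kesten \cite{K86} (see also \cite{DS}), and it works for every $\sigma$. Nummelin's splitting device \cite{Num} turns it into a regeneration structure, which gives exponential mixing across scales (Section~\ref{s.coupling}).

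To prove Theorem~\ref{t.rate} one cannot simply iterate a rate for one interface, because each generation of loops would lose a H\"older exponent. Instead we puncture the domain at a mesoscopic grid and record the homotopy classes of the loops, as in \cite{DKKMO}. We then reveal the lattice configuration in small steps, always filling the unexplored region with continuum percolation. Each step changes the law of the homotopy classes very little in total variation, and these errors merely add up (Section~\ref{s.rate}). A single step uses Cardy's formula with a rate that is uniform over rough domains. Such rates were first obtained, under assumptions on the boundary, in \cite{MNW,BCL}; we give a short proof of the version that we need.

Section~\ref{s.arms} combines the two tools to prove Theorem~\ref{t.arms}. Section~\ref{s.measure} constructs the measures by an $L^2$-approximation in the spirit of \cite{GPS}.

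\section{Arms and loops}

\subsection{Notation and standard estimates}

We view a configuration as a colouring of hexagons, and allow arbitrary translations of the lattice. We write $B(z,r)$ for a disc and $A(z;r,R)$ for an annulus. The positive constants $c,C,M$ may depend on $\sigma$ and change from line to line; $M$ is used for large exponents. A {\bf hexagonal domain} is a bounded simply connected domain that is the interior of a union of hexagons. Its boundary is a simple polygon.

Let $I$ be a point or a closed disc in a Jordan domain $U$. The annulus between $I$ and $U$ consists of the hexagons contained in $U$ that do not meet $I$. An {\bf arm}, or crossing, is a simple monochromatic path in it from the inner to the outer boundary. The event that there are disjoint arms with cyclic colour sequence $\sigma$ is denoted by $\A(I,U)$. We write $\alpha(r,R)$ for the probability of $\A(B(z,r),B(z,R))$, suppressing $\sigma$, $\eta$ and the centre $z$.

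A {\bf crossing cluster} is a monochromatic component of the annulus that contains an arm. Its {\bf flow} is the largest number of disjoint arms in it. By Menger's theorem, this is also the least number of hexagons needed to block all its arms. Crossing clusters are cyclically ordered, and their colours alternate if there is more than one. Writing the colour of each cluster as many times as its flow gives the {\bf word} of the annulus. There are $\sigma$-arms if and only if $\sigma$ is a cyclic subword of it.

We use the FKG and Reimer inequalities, RSW, and the following facts from \cite{K87,SW,Nol}.
\begin{itemize}
\item[(A1)] For $r\ge\eta$, the probability of an arm in $A(z;r,R)$ is at most $C(r/R)^c$.
\item[(A2)] There is $r_\sigma$ such that $\alpha(r,2r)\ge c$ and $\alpha(r_1,r_3)\asymp\alpha(r_1,r_2)\alpha(r_2,r_3)$ whenever all radii are at least $r_\sigma\eta$ and $r_1\le r_2\le r_3$. If $|\sigma|\le6$, one may also take $r_1=0$. We call these inner radii {\bf allowed}.
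\item[(A3)] For $r\ge\eta$, four arms not all of the same colour cross $A(z;r,R)$ with probability at most $C(r/R)^{6/5}$. For six such arms the bound is $C(r/R)^{5/2}$. For three arms in a half-plane with $z$ on its boundary it is $C(r/R)^{3/2}$.
\end{itemize}
The bounds in (A3) are weak forms of the exponents $5/4$, $35/12$ and $2$.

\subsection{The loop topology}\label{ss.loops}

Interfaces are oriented with the open side on the left. For two collections of loops, $d(\Gamma,\Gamma')$ is the infimum of the $\delta$ for which there is a partial matching with two properties. Unmatched loops have diameter at most $\delta$, and matched loops are at uniform distance at most $\delta$ after an orientation-preserving reparametrization.

A {\bf marked domain} is a Jordan domain whose boundary is either monochromatic or split by two points $a,b$ into an open and a closed arc. In the second case we call it a Dobrushin domain. We use the following facts \cite{Sm,CN,CN2,She}.
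\begin{itemize}
\item[(C1)] In a marked domain the interfaces converge to a conformally invariant limit, called {\bf continuum percolation}. It is a nested $\CLE$, or a chordal $\SLE$ from $a$ to $b$ with independent copies of $\CLE$ in the complementary components. This also applies to $\HH$ and its bounded perturbations. A given point almost surely lies on no curve.
\item[(C2)] Let the negative axis of $\HH$ be open and the positive axis closed. Given the $\SLE$ up to time $t$, the remaining domain carries continuum percolation with marked points at the tip and at $\infty$.
\item[(C3)] Let the whole boundary of $\HH$ be open. The exploration that treats the positive axis as closed is again an $\SLE$. Given this curve up to time $t$, the remaining domain carries continuum percolation whose closed arc runs from the tip to the rightmost real point of the hull. Its chordal curve is completed to a loop inside the hull. All other loops lie in the remaining domain or in the hull.
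\end{itemize}

\subsection{From loops to arms}

Here we show that configurations with close loops have the same arms. Let $\omega$ be a colouring of the lattice, and let $\omega'$ be a colouring of a homeomorphic image of a hexagonal lattice. Both are open outside a bounded set. We call them {\bf $\delta$-close} if their tiles in the region considered have diameter at most $\delta$, and their loop collections are at distance less than $\delta$.

\begin{lemma}\label{l.shadow}
If $\omega$ and $\omega'$ are $\delta$-close, then every monochromatic path $\gamma$ of $\omega$ with diameter larger than $\delta$ has a {\bf shadow}. This is a connected set of tiles of the same colour in $\omega'$ that lies within $6\delta$ of $\gamma$ and comes within $\delta$ of every point of $\gamma$.
\end{lemma}

\begin{proof}
Say $\gamma$ is open. After adding one large loop to both collections, we may assume that the open sets are bounded. Move each matched loop of $\omega'$ along straight segments to its partner, and contract each unmatched loop to one of its points. No point moves by more than $\delta$. This defines a linear map $\Theta$ on $1$-chains of the tiling of $\omega'$. An interface edge is replaced by its image, together with the two segments joining it to the original endpoints. Other edges are unchanged.

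Let $T$ be the union of the tiles meeting the $5\delta$-neighbourhood of $\gamma$. For each open cluster $C$ of $\omega'$ restricted to $T$, let $w_C$ be the winding number of the cycle $\Theta\partial C$. Up to constant curves, this cycle consists of interface arcs of $\omega$ and of curves within $\delta$ of $\partial T$. Hence $w_C$ is constant along $\gamma$. Also, $w_C(p)=0$ if $\dist(p,C)>\delta$.

Let $p\in\gamma$. The open tiles outside $T$ are far from $p$, so $\sum_Cw_C(p)$ is the total winding number at $p$ of the matched loops of $\omega$. No unmatched loop of $\omega$ surrounds $p$, since $\gamma$ is too large. The sum therefore equals the winding number of all loops of $\omega$, which is $1$. Any $C$ with $w_C(p)\ne0$ is a shadow.
\end{proof}

\begin{proposition}[Transfer of arms]\label{p.transfer}
Let $\omega$ be percolation in a hexagonal domain $\Omega$ contained in a fixed disc. Let $s$ be small and $\eta\le s^M$, where $M=M(\sigma)$. Outside an event of probability at most $Cs$, the following holds for all $\omega'$ that are $s^M$-close to $\omega$. If $U'\subset U\subset\Omega$ are Jordan domains with $\dist(U',\partial U)\ge s$, and $B(z,r+s)\subset U'$, then
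\[
\omega\in\A(B(z,r),U)\quad\Longrightarrow\quad\omega'\in\A(B(z,r+s),U').
\]
\end{proposition}

\begin{proof}
Put $k=|\sigma|$, $\delta_{k+1}=s/100$, $\delta_j=\delta_{j+1}^{10}$ and $\delta=\delta_0/100$. Choose $M$ with $s^M\le\delta$. By (A3) and union bounds, the following hold with probability at least $1-Cs$, for all annuli in $\Omega$.
\begin{itemize}
\item[(a)] No annulus $A(x;10\delta_j,\delta_{j+1}/10)$, $0\le j\le k$, has six arms not all of the same colour.
\item[(b)] No annulus $A(x;\delta_0,s/100)$ centred on a line of the square grid of spacing $s/100$ has four arms not all of the same colour.
\end{itemize}
Let $A$ be the annulus between $B(z,r)$ and $U$. Its {\it middle} is the part at distance at least $s/10$ from its boundary.

{\it Step 1. If a crossing cluster $C$ of $A$ has $m\le k$ disjoint arms, and $X$ is a set of fewer than $m$ points in the middle, then $C$ has an arm at distance more than $\delta_0$ from $X$.}

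Say $C$ is open. Start with $j=0$. Whenever two points of $X$ are within $\delta_{j+1}$ of each other, discard one and increase $j$. We end with points $x_i$ that are $\delta_{j+1}$-separated, and such that the discs $B(x_i,10\delta_j)$ cover the $\delta_0$-neighbourhood of $X$. The annuli $A_i=A(x_i;10\delta_j,\delta_{j+1}/10)$ are disjoint.

If $A_i$ has more than one open crossing cluster, it has at least two closed arms. By (a) it then has exactly two open crossing clusters, and one of them has flow $1$. So in every case there is a hexagon $v_i$ such that all open arms of $A_i$ avoiding $v_i$ lie in a single cluster of $A_i$. One of the $m$ arms of $C$ avoids every $v_i$. Whenever it visits the inner disc of $A_i$, it enters and leaves through that single cluster. We may therefore reroute it inside $A_i$, which proves the claim.

{\it Step 2. Disjoint arms in $\omega'$.}
Choose a simple closed curve $\Lambda$ on the grid lines of (b) that separates $U'$ from $\partial U$ and is at distance at least $s/3$ from both. The {\it stem} of an arm of $A$ is its part from the last visit to $B(z,r+s/2)$ before it first hits $\Lambda$, up to that first hit.

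Arms of two distinct clusters of the same colour stay $\delta_0$ apart in the middle. Otherwise they would give four arms of that colour in an annulus of (a), separated by two arms of the other colour. Together with (b), this shows that the end of a stem on $\Lambda$ is at distance at least $\delta_0/2$ from the arms of all other clusters.

Let $\Sigma_C$ be the union of shadows of all stems in $C$. These sets are disjoint for distinct $C$. By Step 1 and Lemma~\ref{l.shadow}, fewer than $m$ tiles cannot separate, within $\Sigma_C$, the tiles within $\delta$ of the starts of the stems from the tiles within $\delta$ of their ends. By Menger's theorem, $\Sigma_C$ contains $m$ disjoint paths between these two sets. We keep only their parts after the last visit to $B(z,r+s)$.

{\it Step 3. The cyclic order.}
Each of these paths ends within $\delta$ of the end of a stem. Prolong it, within distance $30\delta$ of that point, to a curve parallel to $\Lambda$ lying just outside all shadows. Paths belonging to different clusters remain disjoint. So the cyclic order of the cluster labels at $\partial B(z,r+s)$ is the order of the ends of the stems on $\Lambda$. That is the cyclic order of the clusters in $A$. Stopping the paths when they first leave $U'$ gives the required arms.
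\end{proof}

\section{The coupling argument}\label{s.coupling}

In this section $\sigma$ is arbitrary. Call an annulus {\bf tight} if its word is exactly $\sigma$. If there are $\sigma$-arms and the annulus is not tight, then $\sigma$-arms and one more arm occur disjointly. Reimer's inequality and (A1) give
\begin{equation}\label{e.tight}
\P\big[A(z;r,R)\text{ has $\sigma$-arms and is not tight}\big]\le C(r/R)^c\,\alpha(r,R).
\end{equation}

\begin{lemma}\label{l.split}
Suppose that a tight annulus $A$ separates $I$ from $\partial U$. Then $\A(I,U)$ occurs if and only if there are $\sigma$-arms from $I$ to the outer boundary of $A$, and $\sigma$-arms from the inner boundary of $A$ to $\partial U$.
\end{lemma}

\begin{proof}
Only the ``if'' part needs proof. By Menger's theorem there is a set $S$ of $|\sigma|$ hexagons that meets every crossing of $A$. Each arm of either family contains exactly one hexagon of $S$. Keep the first family up to $S$, and the second from $S$ on. If two of these pieces met outside $S$, we would get a monochromatic path from $I$ to $\partial U$ avoiding $S$, which is impossible. So the pieces combine into disjoint arms, in the cyclic order of the first family.
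\end{proof}

Next we state the form of arm separation that we need. Here annuli are bounded by concentric lattice rhombi, as in \cite{Nol}; the shape is immaterial for \eqref{e.tight}, (A2) and Lemma~\ref{l.split}. A {\bf block} of ratio $L$ is an annulus with radii $r$ and $4L^2r$. It contains the annulus $A$ with radii $r,Lr$ and the annulus $A'$ with radii $4Lr,4L^2r$. Let $Q(\omega_A,\omega_{A'})$ be the conditional probability that $\sigma$-arms cross the block, given the colours in $A$ and $A'$.

\begin{lemma}\label{l.sep}
For all $L\ge2$ and $\eps>0$ there is $q>0$ such that, if $r/\eta$ is large, there are sets $G,G'$ of configurations in $A,A'$ with $Q\ge q$ on $G\times G'$ and
\[
\P[A\text{ has $\sigma$-arms},\ \omega_A\notin G]\le\eps,\qquad
\P[A'\text{ has $\sigma$-arms},\ \omega_{A'}\notin G']\le\eps .
\]
\end{lemma}

\begin{proof}
We use the separation lemma of Kesten and Nolin \cite[Section 4]{Nol}. Outside an event of probability $\eps/2$, if $A$ has $\sigma$-arms then they can be chosen well-separated at the outer boundary, on a relative scale depending only on $\eps$. Being well-separated also involves a thin layer outside $A$. Let $G$ be the set of $\omega_A$ given which well-separated $\sigma$-arms exist with probability at least $1/2$. Define $G'$ likewise, at the inner boundary of $A'$. The two bounds follow from Markov's inequality.

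Given $\omega_A\in G$, one of a bounded number of landing sequences has conditional probability bounded below. The same holds for $\omega_{A'}\in G'$. The remaining hexagons are independent, so the usual gluing along disjoint corridors, by RSW and the generalized FKG inequality of \cite{Nol}, gives $Q\ge q$.
\end{proof}

When $\sigma$ consists of four alternating arms, a tight annulus $A$ has a {\bf sign} $\chi(A)$. It is $+1$ if the two open crossing clusters are connected inside the filled annulus. Otherwise the two closed ones are connected there, and the sign is $-1$. We put $\chi(A)=0$ if $A$ is not tight. Two nested tight annuli that are crossed by the same four arms have the same sign.

\begin{proposition}[Decoupling]\label{p.mix}
Let $r_1,r_2\le r$ be allowed radii, with $r_\sigma\eta\le r\le R$ and $B(z,R)\subset U$. Let $F\ge0$ be a function of the hexagons not contained in $B(z,R)$, and put $\A_i=\A(B(z,r_i),U)$. Then
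\begin{equation}\label{e.mix}
\left|\frac{\E[\one_{\A_1}F]}{\alpha(r_1,R)}-\frac{\E[\one_{\A_2}F]}{\alpha(r_2,R)}\right|\le C(r/R)^c\,\E F .
\end{equation}
If $\sigma$ consists of four alternating arms and $A^*$ is an annulus separating $B(z,R)$ from $\partial U$, then
\begin{equation}\label{e.sign}
\big|\E[\one_{\A_1}\chi(A^*)F]\big|\le C(r/R)^c\,\alpha(r_1,R)\,\E F .
\end{equation}
\end{proposition}

\begin{proof}
Place $n\ge c\log(R/r)-C$ disjoint blocks in $A(z;r,R)$, numbered from the inside. Let $A_j,A_j',G_j,G_j',Q_j$ refer to block $j$. Remove the configurations that are not tight from $G_j$ and $G_j'$. If $\sigma$ is invariant under exchanging the colours, also intersect each set with its image under this exchange. Block $j$ is {\it good} if $\omega_{A_j}\in G_j$ and $\omega_{A_j'}\in G_j'$, and {\it bad} otherwise.

Let $\beta>0$. By \eqref{e.tight} and (A2) we can choose first $L$ and then $\eps$ so that a block crossed by $\sigma$-arms is bad with conditional probability at most $\beta$. By independence and (A2), for every set $J$ of blocks,
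\[
\P\big[\text{all blocks of $J$ are bad}\bigm|\A(B(z,r_i),B(z,R))\big]\le C_0^{|J|+1}\beta^{|J|},
\]
where $C_0$ does not depend on $L$. Fix $\beta$ so small that, under this conditioning, the probability of at least $n/4$ bad blocks is at most $C2^{-n}$.

Let $\zeta_j$ be independent uniform variables in $[0,1]$. The {\it regeneration} event $\mathcal R_j$ is that block $j$ is good, is crossed by $\sigma$-arms, and $\zeta_j\le q/Q_j$. Let $Y$ depend only on the hexagons and the variables $\zeta$ inside the outer boundary of $A_j$. Let $Y'$ depend only on those outside the inner boundary of $A_j'$. Apply Lemma~\ref{l.split} twice, and integrate out $\zeta_j$ and the hexagons between $A_j$ and $A_j'$. This gives
\begin{equation}\label{e.regen}
\E\big[Y\one_{\A_i}\one_{\mathcal R_j}Y'\big]
=q\;\E\big[Y\one_{G_j}\one_{\mathcal I_{i,j}}\big]\;\E\big[Y'\one_{G_j'}\one_{\mathcal O_j}\big].
\end{equation}
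Here $\mathcal I_{i,j}$ is the event of $\sigma$-arms from $B(z,r_i)$ to the outer boundary of $A_j$, and $\mathcal O_j$ is the event of $\sigma$-arms from the inner boundary of $A_j'$ to $\partial U$. The same formula holds with $B(z,R)$ in place of $U$.

Now take two independent copies of everything. The products
\[
\E[\one_{\A_1}F]\,\alpha(r_2,R)\qquad\text{and}\qquad\E[\one_{\A_2}F]\,\alpha(r_1,R)
\]
are expectations for this pair. Decompose both according to the first block $j$ at which both copies regenerate. The absence of an earlier common regeneration is an event inside $A_j$, and it is symmetric in the two copies. By \eqref{e.regen} and this symmetry, the two contributions of each $j$ are equal.

It remains to bound the contribution of having no common regeneration. Replace $U$ by $B(z,R)$, so that $F$ factors out by independence. Either one copy has at least $n/4$ bad blocks, or at least $n/2$ blocks are good in both. In the second case each of these is a common regeneration with conditional probability at least $q^2$, independently. So the contribution is at most
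\[
C\big(2^{-n}+(1-q^2)^{n/2}\big)\,\alpha(r_1,R)\,\alpha(r_2,R)\,\E F,
\]
which proves \eqref{e.mix}.

For \eqref{e.sign} use a single copy, and decompose according to its first regeneration. On $\A_1\cap\mathcal R_j$ we have $\chi(A^*)=\chi(A_j)|\chi(A^*)|$. The first factor changes sign when all colours in the filled annulus $A_j$ are exchanged. The events $G_j$, $\mathcal I_{1,j}$ and $\mathcal R_1,\dots,\mathcal R_{j-1}$ are invariant under this exchange. So the first expectation on the right of \eqref{e.regen} vanishes. The event of no regeneration is bounded as before.
\end{proof}

\section{A polynomial rate for the loop ensemble}\label{s.rate}

\subsection{Setup and the main estimate}

Let $Z$ be a finite set of {\bf punctures} in a marked domain, not lying on lattice edges. A loop is {\bf essential} if, in the complement of $Z$, it is neither contractible nor homotopic to a small loop around one puncture. The {\bf pattern} of a configuration is the list, with multiplicities, of the homotopy classes of its essential oriented loops. In a Dobrushin domain we add the homotopy class of the chordal interface. By (C1), the law of the discrete pattern converges to that of the continuum pattern. We write $\|\cdot\|$ for total variation distance.

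\begin{proposition}\label{p.pattern}
There are absolute constants $C,M$ with the following property. Let $\Omega_0\subset\D$ be a hexagonal domain of mesh $\eta\le\eps^M$, with open boundary. Suppose that the punctures are at distance at least $\eps$ from each other and from $\partial\Omega_0$. Then the laws of the discrete and continuum patterns in $\Omega_0$ are at total variation distance at most $C\eps$.
\end{proposition}

We will reveal the lattice configuration in steps. A {\bf state} $S$ is a set of revealed hexagons, with their colours, such that every unexplored component is a marked hexagonal domain. Fill these components with independent continuum percolations, and concatenate their chordal curves with the revealed interface arcs. Let $\Phi(S)$ be the law of the resulting pattern in $\Omega_0$. Then $\Phi(\emptyset)$ is the continuum law. We will show that $\Phi$ is almost a martingale, and that we reach a state which determines the pattern.

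We use two elementary observations. A recolouring does not change the pattern if it takes place
\begin{itemize}
\item[(P1)] in a Jordan domain without punctures, along whose boundary the colour changes at most twice; or
\item[(P2)] in the inner disc of an annulus that is crossed by at most two interfaces and whose outer disc contains no puncture.
\end{itemize}
Indeed, at most one strand passes through the modified region. It is replaced by a homotopic strand, and all other affected loops are contractible.

\subsection{Crossing probabilities in rough domains}

We use Koebe's distortion theorem and Beurling's estimate in the following form. If $\varphi:\Omega\to\D$ is conformal and $\dist(\varphi^{-1}(0),\partial\Omega)\ge\rho$, then a connected subset of $\Omega$ of diameter $\delta$ has an image of diameter at most $C(\delta/\rho)^{1/2}$.

A {\bf half-circuit} in an annulus centred on the boundary of $\D$ or $\HH$ is a monochromatic path whose image lies in the annulus and joins its two boundary sides. The extremal length argument in the next lemma comes from Kemppainen and Smirnov \cite{KeS}.

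\begin{lemma}\label{l.rsw}
Let $\varphi$ map a hexagonal domain conformally onto $\HH$ or $\D$, and let $x$ be a boundary point of the image. In the case of $\D$, assume $R\le1$. Suppose that all hexagon images meeting $B(x,R)$ have diameter at most $r$. Then, with probability at least $1-C(r/R)^c$, there are half-circuits of both colours in $A(x;r,R)$.
\end{lemma}

\begin{proof}
By duality and independence, it suffices to show the following for a large constant $L$ and all $r\le t\le R/L$: the preimage $T$ of $A(x;t,Lt)$ has a radial monochromatic crossing with probability at most $1/2$.

Let $\ell$ be the infimal length of a transversal curve in $T$, and $m$ the infimal diameter of a radial one. Fix a radial curve of diameter at most $2m$. Every transversal curve meets it, so it has length at least $\ell$ inside a fixed disc of radius $2m+\ell$. The transversal curves therefore have extremal length at least $\ell^2/\pi(2m+\ell)^2$. This extremal length is at most $\pi/\log L$, so $\ell/m$ is small when $L$ is large. A radial curve meets at least $L-1$ hexagons, so $\eta/m$ is small too.

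Every radial crossing has diameter at least $m$ and meets a fixed transversal curve of length at most $2\ell$. The claim now follows from (A1).
\end{proof}

\begin{proposition}\label{p.cardy}
Let $\varphi:\Omega\to\D$ be a conformal map from a hexagonal domain, with $\dist(\varphi^{-1}(0),\partial\Omega)\ge\rho$. Mark four boundary points, three of which have images at mutual distance at least $c_0$. Then the crossing probability differs from Cardy's formula by at most $C(c_0)(\eta/\rho)^c$.
\end{proposition}

\begin{proof}
By scaling, assume that the distance above equals $1$. By Lemma~\ref{l.rsw} we may move the marked points to mid-edges. Let $u_1,u_2,u_3$ be the three separated ones, in counterclockwise order, and put $\tau=e^{2\pi i/3}$.

We use the observable of Khristoforov and Smirnov \cite{KhS}. For a mid-edge $z$, choose uniformly a set of half-edges of $\overline\Omega$ in which exactly $u_1,u_2,u_3,z$ have odd degree. It consists of loops and two disjoint paths. Let $H_j(z)$ be the probability that $z$ is joined to $u_j$, and let $F=\sum_j\tau^jH_j$. The following facts are proved in \cite{KhS}.
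\begin{itemize}
\item[(i)] $\sum_k\tau^kF(z_k)=0$ for the mid-edges $z_1,z_2,z_3$ around an interior vertex, in counterclockwise order.
\item[(ii)] On the boundary arc opposite to $u_j$ we have $H_j=0$, and the other two values are the two complementary crossing probabilities. In particular, $F$ maps this arc into the side opposite to $\tau^j$ of the triangle $\triangle$ with vertices $\tau,\tau^2,\tau^3$.
\item[(iii)] $|F(z)-F(z')|\le C\big(|z-z'|/\dist(z,\partial\Omega)\big)^c$.
\end{itemize}
We need one more property.
\begin{itemize}
\item[(iv)] If $u$ is a boundary mid-edge and $|\varphi(z)-\varphi(u)|\le s$, where $s\ge\eta^{1/2}$, then $|F(z)-F(u)|\le Cs^c$.
\end{itemize}
To see this, join $z$ to $u$ by a lattice path whose image has diameter $O(s)$. Taking the symmetric difference with this path is a bijection between the configurations for $z$ and for $u$. It changes the pairing only if the strands from all three $u_j$ reach the path.

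Choose an annulus around $\varphi(u)$ of ratio $cs^{-1/2}$ that surrounds the path, contains no marked point and surrounds at most one $u_j$. At least two strands would have to cross it. A uniform configuration is the symmetric difference of a fixed one with the boundary of a uniform set of hexagons. We may take the fixed one to use only boundary edges in this annulus, so that the strands there are percolation interfaces. A strand can pass a half-circuit only at one of its two feet, and on each side it does so for just one of the two colours. So if there are half-circuits of both colours, at most one strand crosses. Lemma~\ref{l.rsw} gives (iv).

Let $\Omega_s=\varphi^{-1}((1-s)\D)$, where $s$ is a small power of $\eta$. This set has diameter at most $Cs^{-2}$ and is at distance at least $cs^2$ from $\partial\Omega$. By (i), $F$ has a primitive $\Psi$ on the centres of the hexagons: its increment along a dual edge is that edge times the value of $F$ at its midpoint. Extend $\Psi$ affinely to the triangles, and extend $F$ by its value at the nearest mid-edge.

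By (iii), $|\bar\partial\Psi|+|\partial\Psi-F|\le C\eta^cs^{-C}$ on $\Omega_{s/2}$. Subtracting the Cauchy transform of $\bar\partial\Psi$, we get a holomorphic $\Psi_0$ with $|\Psi-\Psi_0|\le C\eta^cs^{-C}$ there. Cauchy's formula on circles of radius $t$, together with (iii), gives
\[
|\Psi_0'-F|\le Cs^{-C}\big(t^c+\eta^c/t\big)\quad\text{on }\Omega_s .
\]
Choosing first $t$ and then $s$ as suitable powers of $\eta$ makes this $O(s)$.

Let $\psi:\Omega\to\triangle$ be the conformal map with $\psi(u_j)=\tau^j$, and put $E=\Psi_0'-\psi$. This function is bounded and holomorphic on $\Omega_s$. By (ii) and (iv), each value of $E$ on $\partial\Omega_s$ is within $Cs^c$ of one of the lines $i\tau^j\R$. Hence $|\operatorname{Re}E^3|\le Cs^c$ on $\partial\Omega_s$, and so throughout $\Omega_s$. The conjugate function $\operatorname{Im}E^3$ then oscillates by at most $Cs^c\log(1/s)$ on $\Omega_{2s}$. Near $u_1$, both $F$ and $\psi$ are within $Cs^c$ of two sides of $\triangle$, so $E=O(s^c)$ there. It follows that $E=O(s^c)$ on $\Omega_{2s}$, with a smaller $c$. By (iv), $F-\psi=O(s^c)$ on the boundary. This is Cardy's formula in Carleson's form.
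\end{proof}

\subsection{A regular step}\label{ss.regular}

Let $\Omega$ be an unexplored component. A {\bf chart} is a conformal map $\varphi:\Omega\to\HH$ that sends all punctures of $\Omega$ outside $B(0,100)$, and sends to $0$ a boundary vertex $a$ that belongs to only one hexagon of $\Omega$. In a Dobrushin component we require that $a$ be a marked point and that $\varphi(b)=\infty$. Exchanging the colours if necessary, we assume that the negative axis is open. In a monochromatic component we {\it pretend} during the step that the positive axis is closed.

Reveal the hexagon at $a$, and pass to the unexplored component adjacent to $\varphi^{-1}(\infty)$. On its boundary there is a new colour change at an end of the arc shared with that hexagon; call it the {\bf tip}. Reveal the hexagon at the tip, and continue in the same way.

We interpolate these hulls by a curve. It runs from the old tip through the new hexagon to the other end of the shared arc, and then along the arc to the new tip. Its image is a Loewner chain $g_t$ with a continuous driving function $W$. A {\bf regular step} stops after the first hexagon for which the capacity time reaches $\eps$. It is {\bf aborted} if $|W|$ reaches $1$ earlier. In either case the hull lies in $B(0,5)$, and we reveal all hexagons in it.

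The result is a state. In the monochromatic case, the true closed arc of the remaining component runs from the tip to the rightmost real point of the hull. We denote the image of that point under $g_t$ by $O_t$.

\begin{lemma}\label{l.regular}
Suppose that $\dist(\varphi^{-1}(100i),\partial\Omega)\ge\rho_1$ and $\eps<1/20$. If a regular step leads from $S$ to $S'$, then
\[
\P[\text{the step is aborted}]+\big\|\E\,\Phi(S')-\Phi(S)\big\|\le C\big((\eta/\rho_1)^c+e^{-c/\eps}\big).
\]
\end{lemma}

\begin{proof}
{\it The driving function.} This part follows \cite{LSW2,BJK}. Let $\delta$ be a small power of $\eta/\rho_1$. By Beurling's estimate, one hexagon changes $W$ by $O((\eta/\rho_1)^{1/2})$ and $t$ by $O(\eta/\rho_1)$. Group the hexagons into stages, ending a stage once $|\Delta W|\ge\delta$ or $\Delta t\ge\delta^2$. All estimates below apply as long as $|W|\le1$ and $t\le1$.

At the start of a stage, mark the boundary points with images $W-\lambda$, $W$, $W+1-\lambda$ and $\infty$. The conditional probability of an open crossing from the first arc to the third is a martingale. At the end of the stage it is the corresponding crossing probability in the smaller domain. By Proposition~\ref{p.cardy}, it is given at both times by Cardy's function $\mathcal F$ of the cross-ratio, up to $O(\delta^3)$. By Loewner's equation, the cross-ratio $\lambda$ changes by
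\[
\Delta W+2\,\Delta t\,\frac{1-2\lambda}{\lambda(1-\lambda)}+O(\delta^3).
\]
Since $\mathcal F'$ is proportional to $(\lambda(1-\lambda))^{-2/3}$, Taylor's formula gives, conditionally on the past,
\[
\E[\Delta W]+\frac{1-2\lambda}{\lambda(1-\lambda)}\,\E\big[2\Delta t-\tfrac13(\Delta W)^2\big]=O(\delta^3).
\]
Taking $\lambda=1/3$ and $\lambda=2/3$ shows that $\E[\Delta W]$ and $\E[(\Delta W)^2-6\Delta t]$ are $O(\delta^3)$. In particular $\E[\Delta t]\ge\delta^2/8$.

Embed the martingale of the compensated increments of $W$ in a Brownian motion $B$, by Skorokhod's theorem. Let $T_m$ be the embedding times, and let $t_m$ be the capacity time after $m$ stages. The increments of $T_m-6t_m$ have conditional mean $O(\delta^3)$ and second moment $O(\delta^4)$. By Doob's inequality, outside an event of probability $C\delta$ we have $|T_m-6t_m|\le\delta^{1/2}$ for all $m\le\delta^{-2}$. For the same reason, $\delta^{-2}$ stages suffice to reach time $\eps$. Put $W'_t=B_{6t}$ and $\beta=\delta^{1/5}$. The modulus of continuity of $B$ now shows that, outside an event of probability $C(\delta+e^{-c/\eps})$, the step is not aborted and
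\[
\sup_{t\le\eps}|W_t-W'_t|\le\beta,\qquad\sup_{t\le\eps}|W'_t|\le1/2 .
\]

{\it A common subdomain.} Let $g,W,O$ refer to the end of the lattice step. Let $\hat g,W',O'$ refer to the $\SLE$ driven by $W'$, at time $\eps$. By (C2) or (C3), $\Phi(S)$ is the average of the laws obtained by filling the complement of the $\SLE$ hull with continuum percolation. It therefore suffices to compare the two fillings on the event above. In both, the chordal curve is completed through the hull, where there are no punctures. The overshoot of the lattice step beyond time $\eps$ changes $g$ by $O(\beta)$, and we absorb it in the errors.

We have $|O-O'|\le C\beta$. Indeed, $O_t$ is the infimum of the points whose backward flow line stays to the right of the driving function. If a line does so for one driving function, then by comparison the line started $\beta$ further right does so for the other.

Let $y=\beta^{1/4}$. Gronwall's inequality for the backward flow gives $|g^{-1}-\hat g^{-1}|\le C\beta/y$ and $|(\hat g^{-1})'|\ge cy$ at heights at least $y/2$; see \cite{JRW}. By Koebe's theorem, $\psi=\hat g\circ g^{-1}$ is defined there and $|\psi(w)-w|\le Cy^2$. The same bound holds for $|\operatorname{Re}w|\ge9$, where the flow stays away from the singularities.

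Let $V=[-10,10]\times[0,y]$. Then $g^{-1}(\HH\setminus V)$ is a subdomain of both remaining domains. In the chart $\hat g$ it is $\HH\setminus V'$, where the sides of $V'$ are $C^1$-close to those of $V$. We mark it at the points $W+iy$ and, in the monochromatic case, $O+iy$ of the chart $g$. By conformal invariance, it is enough to show that removing $V$ or $V'$ from $\HH$, and moving the marked points by $O(y)$ in this way, changes the law of the continuum pattern by $O(y^c)$.

{\it Removing the strip.} By (C1) we may prove this for percolation in $\HH$ with mesh much smaller than $y$. Colour the lower half-plane so that each marked point emits one interface: a vertical ray from a single finite marked point, or a semicircle between two. Removing the strip amounts to painting its hexagons with the colour of the axis below, except within $O(y)$ of the marked points. Cut the strip by vertical lines into $O(1/y)$ cells of diameter $O(y)$.

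First paint the cells within $y^{1/4}$ of the marked points. If two marked points are within $y^{1/8}$ of each other, surround both by an annulus of radii $3y^{1/8}$ and $1$. Otherwise surround each by an annulus of radii $2y^{1/4}$ and $y^{1/8}/2$. By (P2), the pattern changes only if four interfaces cross one of these annuli. This requires a percolation arm, so it has probability $O(y^c)$.

Then paint the other cells one by one. By (P2), a change requires four alternating arms from the current cell to distance $y^{1/4}/2$. In this annulus the lower half-plane and the painted cells have one colour, and each painted cell is attached to the axis. After trimming the annulus by $O(y)$, three of the arms are therefore arms of the original percolation in $\HH$. By (A3), the total probability is $O(y^{-1}y^{9/8})$. This completes the proof.
\end{proof}

\subsection{A splitting step}

A regular step makes little progress if the punctures look very close to the boundary from the tip. We treat this case separately. Let $\Omega$ be a Dobrushin component with at most $N$ punctures and at least one. Map it to $\HH$ with $a\mapsto\infty$ and $b\mapsto0$. Scale so that the images $w_j=x_j+ih_j$ of the punctures satisfy $\max|w_j|=1$. Given a small $\theta$, call $\Omega$ {\bf flat} if $h_j<\theta$ for all $j$.

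Put $L=\theta^{-1/4}$, and call $B(x_j,Lh_j)$ the {\bf zone} of $w_j$. A {\bf splitting step} in a flat component follows the interface from $a$ by the usual exploration. It stops when the interface ends, or just before a hexagon meeting a zone would be revealed. Each hexagon is revealed at a colour change of its component, so the result is again a state. The step is {\bf successful} if some puncture of $\Omega$ ends up in a monochromatic component.

\begin{lemma}\label{l.splitting}
Suppose that the punctures of a flat component are at distance at least $\rho$ from its boundary, and $\eta\le c\rho\,\theta^3$. Then a splitting step is unsuccessful with probability at most $CN\theta^c$. For every outcome $S'$, we have $\|\Phi(S')-\Phi(S)\|\le CN\theta^c$.
\end{lemma}

\begin{proof}
We start with the second claim. Take percolation in $\Omega$ with a much finer mesh. Compare it with the configuration in which the newly revealed region is painted with its colours. By (C1), as the fine mesh tends to $0$, the laws of the two patterns converge to those defining $\Phi(S)$ and $\Phi(S')$.

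By Lemma~\ref{l.rsw}, with probability $1-CN\theta^c$ each $A(x_j;2h_j,Lh_j/2)$ contains a half-circuit whose colour is that of the boundary at $x_j$. Consider the region adjacent to $\infty$ above all these half-circuits. It contains no puncture, and it contains the painted hexagons. The open half-circuits are attached to the open boundary arc, and the closed ones to the closed arc. By planarity, the boundary of this region has only two colour changes. By (P1), the two patterns agree.

For the first claim we work at mesh $\eta$. By Beurling's estimate, the hexagon images in $B(x_j,2L^3h_j)$ have diameter at most $CL^6(\eta/\rho)^{1/2}h_j\le h_j/10$. So Lemma~\ref{l.rsw} gives the following with probability $1-CN\theta^c$.
\begin{itemize}
\item If $|x_j|>L^2h_j$, then $A(x_j;2Lh_j,L^2h_j/2)$ contains a half-circuit of the boundary colour.
\item If $|x_j|\le L^2h_j$, then $A(0;3L^2h_j,L^3h_j)$ contains half-circuits of both colours.
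\end{itemize}
The interface never enters a zone of the first kind. Before entering a zone of the second kind, it must touch the boundary on both sides of $0$, within distance $L^3\theta=\theta^{1/4}$. A puncture with $|w_j|=1$ is of the first kind. Hence, when the step stops, either the interface is complete, or it has separated this puncture from $b$ and will not return to its component. In both cases that component is monochromatic.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition~\ref{p.pattern}]
There are $N\le C\eps^{-2}$ punctures. We will choose $\rho$, then $\theta$, then the bound on $\eta$ as powers of $\eps$. Start from the empty state. As long as it is possible, perform one of the following steps, chosen by any fixed rule.
\begin{enumerate}
\item {\it A monochromatic component with at least two punctures.} Map it to $\HH$ with one puncture at $1000Ni$. Among $N+1$ disjoint discs of radius $200$ centred in $[-1000N,1000N]$, one contains no puncture. Translate a suitable vertex near its centre to $0$, and perform a regular step.
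\item {\it A Dobrushin component with punctures that is not flat.} Perform a regular step in the chart $-100/w$.
\item {\it A flat component.} Perform a splitting step.
\end{enumerate}
We declare failure, and stop, if a step is aborted or unsuccessful, or if a revealed hexagon comes within $\rho$ of a puncture. If the procedure ends without failure, every component with a puncture is monochromatic and has only one puncture. Then $\Phi$ is the point mass at the discrete pattern.

{\it The exploration stays away from the punctures.} By (A1), with probability $1-CN(\rho/\eps)^c$ every puncture $z$ is surrounded by an interface loop $\ell_z$ in $A(z;2\rho,\eps/2)$. Choose $\rho$ so that the error is $O(\eps)$. Call a hexagon {\it deep} if it lies inside some $\ell_z$ and does not touch it. We claim that no deep hexagon is ever revealed at a tip.

Consider the first one. The other two hexagons at that tip lie inside $\ell_z$. They border the current component, so they were revealed at earlier tips and are not deep. Both touch $\ell_z$ from inside, so they have the same colour. The colour change at the tip is therefore a pretended one. Thus one of the two hexagons borders the monochromatic component in which the current step of type 1 began. But the hexagons bordering that component form a monochromatic connected set around two punctures, so none of them is inside $\ell_z$. This proves the claim. All other revealed hexagons lie in pockets without punctures, so the discs $B(z,\rho)$ are never touched.

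{\it The number of steps.} In the chart of a regular step, some puncture has an image $w$ with $\operatorname{Im}w/|w|^2\ge q$. Here $q=c/N$ for type 1 and $q=\theta/100$ for type 2. The hyperbolic distance from $w$ to $100i$ is $O(\log(1/q))$. So Lemma~\ref{l.regular} applies with $\rho_1=c\rho q^C$.

By Loewner's equation, the logarithm of the conformal radius at this puncture decreases at rate $4(\operatorname{Im}g_t(w))^2/|g_t(w)-W_t|^4\ge cq^2$. It drops by at least $c\eps q^2$ during the step. The conformal radii stay between $\rho$ and a constant. Hence the numbers of steps of types 1 and 2 satisfy
\[
n_1\le CN^3\eps^{-1}\log(1/\rho),\qquad n_2\le CN\theta^{-2}\eps^{-1}\log(1/\rho).
\]
Give weight $3$ to each monochromatic component with a puncture, and weight $2$ to each Dobrushin component with a puncture. The total weight is at most $3N$. A step of type 1 lowers it by at most $1$, a step of type 2 preserves it, and a successful step of type 3 raises it. So $n_3\le3N+n_1+1$, and this bound does not involve $\theta$.

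{\it Summing the errors.} By Lemmas~\ref{l.regular} and~\ref{l.splitting}, the distance between the discrete and continuum laws is at most
\[
C\eps+Cn_3N\theta^c+C(n_1+n_2)\big((\eta/\rho_1)^c+e^{-c/\eps}\big),
\]
where the $n_i$ stand for their upper bounds and $\rho_1$ for its smallest value. Choose $\theta$ as a power of $\eps$ so that the second term is $O(\eps)$. Then choose $M$ so that the third is $O(\eps)$ and Lemma~\ref{l.splitting} applies.
\end{proof}

\subsection{From patterns to loops}

\begin{proof}[Proof of Theorem~\ref{t.rate}]
Let $\D_\eta$ be the largest hexagonal domain in $\D$, and let $\eps$ be a small power of $\eta$. Move each point of $\eps\Z^2$ by at most $\eps/10$, so that it is either outside $\overline\D$ or at distance at least $\eps/20$ inside $\D_\eta$. Call the resulting set $Z$. By Proposition~\ref{p.pattern}, we can couple percolation and $\CLE$ in $\D_\eta$ so that their patterns agree with probability $1-C\eps$.

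Join neighbouring points of $Z$ by segments. A loop traces a closed walk on the faces of this grid. Erasing all backtracks gives its {\it taut walk}, which depends only on the homotopy class. Put $\delta=\eps^{1/20}$. We claim that, with probability $1-C\delta$, every loop is within distance $C\delta$ of its taut walk, or of a point if it is contractible.

The universal cover of the graph of faces is a tree. The walk is obtained from the taut walk by inserting excursions that lift to closed walks in this tree. It suffices to show that they all have diameter at most $\delta$. Select rows and columns of the grid at spacing about $\delta/20$, and suppose that an excursion has diameter more than $\delta$.

Consider the geodesic in the tree from the root of the excursion to its farthest point in the plane. It crosses an edge $e$ of a selected row or column at distance at least $\delta/10$ from both of its ends. The excursion crosses $e$ on the way out and again on the way back. So four interface strands cross the annulus of radii $2\eps$ and $\delta/20$ around $e$.

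Away from $\partial\D$ this has probability at most $C(\eps/\delta)^{6/5}$, by (A3). If $e$ is at distance $t\in[\eps,\delta]$ from $\partial\D$, we get four arms up to distance of order $t$. From there on we get three arms in a half-plane, since only one of the four sectors can contain exterior hexagons. This gives the same bound, and so does the case $t<\eps$. There are $O(\eps^{-1}\delta^{-1})$ choices of $e$, so the total probability is $O(\eps^{1/5}\delta^{-11/5})=O(\delta)$.

The claim holds equally for percolation of any finer mesh in $\D_\eta$, hence for $\CLE$ in $\D_\eta$. When the patterns agree, match essential loops of the same class. They are within $C\delta$ of each other, and all other loops have diameter at most $C\delta$. Finally, the normalized conformal map from $\D_\eta$ to $\D$ is uniformly $O(\eta\log(1/\eta))$-close to the identity \cite{War}. It carries our $\CLE$ to a $\CLE$ in $\D$.
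\end{proof}

\section{Ratio limits and sharp asymptotics}\label{s.arms}

\begin{proof}[Proof of Theorem~\ref{t.arms}]
Couple two lattices, with arbitrary translations, to the same $\CLE$ by Theorem~\ref{t.rate}. Proposition~\ref{p.transfer} then gives
\begin{equation}\label{e.compare}
\alpha^\eta(r,R)\le\alpha^{\eta'}(r+s,R-s)+Cs\qquad\text{if }\eta,\eta'\le s^M\text{ and }r+2s<R\le1,
\end{equation}
where we rescaled by a constant to fit the annuli in the disc.

Let $p$ be the right-continuous version of the nondecreasing function $t\mapsto\limsup_{\eta\to0}\alpha^\eta(t,1)$. It is positive by (A2). By \eqref{e.compare} and scaling, $\alpha^\eta(r,R)\to p(r/R)$ at the continuity points of $p$. Letting one of the two meshes tend to $0$ in \eqref{e.compare}, we get, for $\eta\le s^M$,
\begin{equation}\label{e.sandwich}
p\Big(\frac{r-2s}{R+2s}\Big)-Cs\le\alpha^\eta(r,R)\le p\Big(\frac{r+2s}{R-2s}\Big)+Cs .
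\end{equation}

Apply \eqref{e.mix} with $F=1$, $R=1$ and $U=B(z,\lambda)$, where $\lambda\ge1$, and let $\eta\to0$. This gives
\[
\left|\frac{p(t_1/\lambda)}{p(t_1)}-\frac{p(t_2/\lambda)}{p(t_2)}\right|\le C\max(t_1,t_2)^c,
\]
first outside a countable set and then everywhere by right-continuity. So $p(t/\lambda)/p(t)$ has a limit as $t\to0$. The limit is positive, monotone and multiplicative in $\lambda$, hence equals $\lambda^{-\xi}$ for some $\xi$. Therefore $t^{-\xi}p(t)$ changes by a factor $1+O(t^c)$ when $t$ is divided by any $\lambda\in[1,2]$. Multiplying over dyadic scales yields
\[
p(t)=\bar\kappa\,t^\xi\big(1+O(t^c)\big),\qquad\bar\kappa>0 .
\]
Insert this into \eqref{e.sandwich} with $s=r^{\xi+2}$. For a larger $M$, and uniformly in the centre,
\begin{equation}\label{e.disc}
\alpha^\eta(r,R)=\bar\kappa\,(r/R)^\xi\big(1+O((r/R)^c)\big)\qquad\text{if }\eta\le r^M\text{ and }r\le R\le1 .
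\end{equation}

Now let $r_1$ be $0$, or an allowed fixed multiple of $\eta$, and take $r_2=\eta^{1/M}$ in \eqref{e.mix}. By \eqref{e.disc},
\[
\frac{\alpha^\eta(r_1,\lambda/2)}{\alpha^\eta(r_1,1/2)}=\lambda^{-\xi}\big(1+O(\eta^c)\big),\qquad1\le\lambda\le2 .
\]
In lattice units, this says that $n^\xi$ times the probability of $\sigma$-arms to distance $n$ changes by a factor $1+O(n^{-c})$ between $n$ and $\lambda n$. So it converges to a positive limit, with error $O(n^{-c})$. In particular $\xi=\xi_\sigma$.
\end{proof}

By (A2), we also obtain $\alpha^\eta(r,R)\asymp(r/R)^\xi$ for all $r_\sigma\eta\le r\le R$.

\section{The limit measures}\label{s.measure}

From now on $|\sigma|\le4$, so that $\xi<2$. Fix a compact set $K\subset U$. Constants $C$ may depend on $K$, $D$ and a lower bound for $\dist(K,\partial U)$. Exponents depend only on $\sigma$.

\subsection{The $L^2$-approximation}

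Call a radius $r$ {\bf admissible} if $r=0$ or $\eta\le r^M$, with $M$ as in \eqref{e.disc}. Put $N(0)=\kappa_\sigma\eta^\xi$ and $N(r)=\bar\kappa r^\xi$ for $r>0$, and define
\[
X^U_r(z)=\frac{\one_{\A(B(z,r),U)}}{N(r)},\qquad\nu_\eta^U(\phi)=\int\phi(z)X^U_0(z)\,dz .
\]
A hexagon has area $\frac{\sqrt3}2\eta^2$. So $\mu^U_\eta(\phi)$ differs from $\frac2{\sqrt3}\kappa_\sigma\nu^U_\eta(\phi)$, in $L^1$, by at most a constant times the modulus of continuity of $\phi$ at $\eta$. We work with $\nu_\eta^U$.

Let $r>0$ be admissible, and let $r_1,r_2\le r$ be admissible. By Theorem~\ref{t.arms} and \eqref{e.disc}, $\alpha(r_i,R)=N(r_i)R^{-\xi}(1+O((r/R)^c))$. So, for $R\le1$ and $F$ as in Proposition~\ref{p.mix}, \eqref{e.mix} becomes
\begin{equation}\label{e.mixX}
\big|\E\big[(X^U_{r_1}(z)-X^U_{r_2}(z))F\big]\big|\le C(r/R)^cR^{-\xi}\,\E F .
\end{equation}

\beg{}in{proposition}\label{p.L2}
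Let $r$ be small, positive and admissible. Let $r_1(\cdot),r_2(\cdot)$ be measurable functions with admissible values in $[0,r]$. For $|\phi|\le1$ supported in $K$,
\[
\E\bigg[\Big(\int\phi(z)\big(X^U_{r_1(z)}(z)-X^U_{r_2(z)}(z)\big)\,dz\Big)^2\bigg]\le Cr^c .
\]
\end{proposition}

\begin{proof}
Choose scales $r\ll t\ll R\ll1$, and expand the square as an integral over $z,w\in K$. For admissible $r',r''\le r$ we have
\[
\E\big[X^U_{r'}(z)X^U_{r''}(w)\big]\le C|z-w|^{-\xi}.
\]
If $r',r''$ and $\eta$ are less than $|z-w|/4$, this follows by considering two disjoint annuli around $z$ and $w$ and one around both. Otherwise, bound the factor with the larger normalization by its maximum. So the pairs with $|z-w|\le4R$ contribute $O(R^{2-\xi})$.

Let $|z-w|>4R$ and $F=\one_{\A(B(w,r''),U)}$. Let $F^+$ and $F^-$ be the values of $F$ after the hexagons in $B(z,t)$ are painted open and closed, respectively. All three variables are bounded by the indicator of $\A(B(w,r''),B(w,R))$. This event is independent of $B(z,R)$ and has probability at most $CN(r'')R^{-\xi}$.

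Divide $A(z;2t,R)$ into four annuli of equal ratio, and let $\mathcal T$ be the event that all four are tight. By \eqref{e.tight} and (A2),
\begin{equation}\label{e.nontight}
\E\big[X^U_{r'}(z)\one_{\mathcal T^c}\,(F+F^++F^-)\big]\le C(t/R)^cR^{-2\xi}N(r'').
\end{equation}

Suppose first that $\sigma$ has at most two colour changes. We claim that $F=F^+$ on $\mathcal T$. Each of the four annuli has at most one crossing cluster of each colour. Any set of at most three hexagons misses one of these annuli. So a monochromatic path that avoids such a set, and has its ends outside $B(z,R)$, can be rerouted to avoid both the set and $B(z,t)$.

Consider now the annulus between $B(w,r'')$ and $U$. By the rerouting, the connections between its boundary hexagons do not depend on the colours in $B(z,t)$. By Menger's theorem, neither do the flows of its crossing clusters, truncated at $4$. This proves the claim.

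The only other sequence of length at most four is the alternating one. For it, $F$ is determined by the connections between the boundary hexagons of the annulus around $w$. Let $A^*$ be one of the four annuli around $z$. On $\mathcal T$, these connections depend on the colours in $B(z,t)$ only through $\chi(A^*)$. On $\A(B(z,r'),U)$, painting $B(z,t)$ open makes this sign $+1$, and painting it closed makes it $-1$. On the intersection of the two events, therefore,
\[
F=\tfrac12(F^++F^-)+\tfrac12\chi(A^*)(F^+-F^-).
\]

In both cases we make the replacement at the cost of \eqref{e.nontight}. Then we apply \eqref{e.mixX}, and in the alternating case \eqref{e.sign}, with $t$ in the role of $R$. This gives
\[
\big|\E\big[(X^U_{r_1(z)}(z)-X^U_{r_2(z)}(z))X^U_{r''}(w)\big]\big|\le C(t/R)^cR^{-2\xi}+C(r/t)^c(tR)^{-\xi}.
\]
Take $t=R^{M}$ and $r=t^{M}$ with a sufficiently large $M$. All error terms are then powers of $r$.
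\end{proof}

\subsection{The mean}

Let $f:D\to\widetilde D$ be a conformal map between bounded Jordan domains, extended to a homeomorphism of the plane. By (C1), we can couple percolations $\omega_\eta$ in $D$ and $\tilde\omega_\eta$ in $\widetilde D$ so that their loops converge to $\Gamma$ and $f(\Gamma)$. For any $\delta>0$, the colourings $\omega_\eta$ and $f^{-1}(\tilde\omega_\eta)$ are $\delta$-close with probability tending to $1$.

Let $K\subset U'$, $\overline{U'}\subset U$ and $\lambda>1$. If $r>0$ is small and $s$ is much smaller, then $f(B(z,r+s))\subset B(f(z),\lambda|f'(z)|r)$ for all $z\in K$. By Proposition~\ref{p.transfer}, with probability tending to $1$ as $\eta\to0$,
\begin{equation}\label{e.conf}
X^U_r(z)[\omega_\eta]\le\big(\lambda|f'(z)|\big)^\xi\,X^{f(U')}_{\lambda|f'(z)|r}(f(z))[\tilde\omega_\eta]\qquad\text{for all }z\in K .
\end{equation}

\begin{lemma}\label{l.mean}
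For $z\in U$, we have $\E X^U_0(z)\to\crad(z,U)^{-\xi}$ as $\eta\to0$.
\end{lemma}

\begin{proof}
By \eqref{e.mixX} with $F=1$, we may replace $X_0^U$ by $X^U_r$ and let first $\eta\to0$, then $r\to0$. The expectation does not depend on the ambient domain. For a disc centred at $z$, the claim is \eqref{e.disc}.

For the upper bound, take $U$ itself as the ambient domain and let $f:U\to\D$ send $z$ to $0$. Apply \eqref{e.conf} to the preimages of two discs with radii close to $1$. This gives the bound $|f'(z)|^\xi=\crad(z,U)^{-\xi}$. For the lower bound, take a Jordan domain $D\supset\overline U$ and $f:D\to\D$ with $f(z)=0$. Apply \eqref{e.conf} to $f^{-1}$, with a centred disc containing $f(\overline U)$ as the larger domain and $f(U)$ as the smaller. This gives the bound $\crad(z,D)^{-\xi}$. Now let $D$ decrease to $U$.
\end{proof}

\subsection{Convergence of the counting measures}

\begin{proof}[Proof of Theorem~\ref{t.measure}]
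It suffices to treat $0\le\phi\le1$ supported in $K$. Let $U'\subset U$ be a Jordan domain containing a fixed neighbourhood of $K$. Let $r$ be small and $s=r^{\xi+2}\le\dist(U',\partial U)$. Suppose that $\eta,\eta'\le s^M$, and that $\omega_\eta$ and $\omega_{\eta'}$ are $s^M$-close with probability $1-Cs$. By Proposition~\ref{p.transfer}, outside an event of probability $Cs$,
\[
X^U_r(z)[\omega_\eta]\le(1+s/r)^\xi\,X^{U'}_{r+s}(z)[\omega_{\eta'}]\qquad\text{for all }z\in K .
\]
On the exceptional event we use $X_r^U\le Cr^{-\xi}$. Applying Proposition~\ref{p.L2} to both sides gives
\begin{equation}\label{e.onesided}
\E\big(\nu^U_\eta(\phi)-\nu^{U'}_{\eta'}(\phi)\big)_+\le Cr^c .
\end{equation}
Moreover $\nu^{U'}_{\eta'}(\phi)\ge\nu^U_{\eta'}(\phi)$. By Lemma~\ref{l.mean} and dominated convergence,
\begin{equation}\label{e.gap}
\lim_{\eta'\to0}\E\big[\nu^{U'}_{\eta'}(\phi)-\nu^U_{\eta'}(\phi)\big]=\int\phi(z)\big(\crad(z,U')^{-\xi}-\crad(z,U)^{-\xi}\big)\,dz,
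\end{equation}
which tends to $0$ as $U'$ increases to $U$.

Consider any coupling in which $\Gamma_\eta\to\Gamma$ in probability. By \eqref{e.onesided} and \eqref{e.gap}, $\nu_\eta^U(\phi)$ is Cauchy in $L^1$. Take two such sequences that are conditionally independent given $\Gamma$. The same estimates show that their limits agree almost surely. So the limit is a function of $\Gamma$, and it does not depend on the coupling. A countable dense family of test functions defines a locally finite limit measure $\nu^U$. We put $\mu^U=\frac2{\sqrt3}\kappa_\sigma\nu^U$. Its mean is given by Lemma~\ref{l.mean}.

For the rate, use the coupling of Theorem~\ref{t.rate}, and add configurations $\omega_{\eta'}$ whose loops converge to $\Gamma$. We may then take $r$ and $s$ to be powers of $\eta$. Since $\partial U$ is Lipschitz, there are Jordan domains $U^-\subset U\subset U^+$ whose boundaries are at distance at least $s$ from $\partial U$, such that every point of $\partial U^-$ is within $Cs$ of $\partial U^+$. By Beurling's estimate, their conformal radii on $K$ differ by $O(s^{1/2})$.

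Apply \eqref{e.onesided} to $U^-\subset U$. Apply it also to $U\subset U^+$, with the two meshes exchanged. Letting $\eta'\to0$, we obtain
\[
\E\big(\nu_\eta^U(\phi)-\nu^{U^-}(\phi)\big)_++\E\big(\nu^{U^+}(\phi)-\nu_\eta^U(\phi)\big)_+\le C\eta^c .
\]
We have $\nu^{U^+}\le\nu^U\le\nu^{U^-}$ on $K$, and the means of these measures differ by $O(s^{1/2})$. The rate follows.
\end{proof}

\begin{remark}
Our definition of importance ignores the colour of the site itself. For the backbone or the frontier one may prefer to prescribe it. If $\sigma$ has at most two colour changes, this just halves the limit. To see this, multiply $X_0^U(z)$ by $\one_{\{z\text{ open}\}}-\frac12$ in the proof of Proposition~\ref{p.L2}. After $F$ is replaced by $F^+$, the off-diagonal terms vanish by independence.
\end{remark}

\subsection{Covariance of the limit}

\begin{proof}[Proof of Theorem~\ref{t.cov}]
Let $\phi\ge0$ be continuous and supported in $K$. Multiply \eqref{e.conf} by $\phi(z)|f'(z)|^{2-\xi}$ and integrate over $z$. On the right, the total power of $|f'|$ is $2$, which is the Jacobian of $w=f(z)$. Proposition~\ref{p.L2} allows variable radii, so it applies to both sides. Let $\eta\to0$, then $r\to0$, and then let $\lambda\downarrow1$ and $U'\uparrow U$, using \eqref{e.gap}. We get
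\[
\mu^U(\Gamma)\big(|f'|^{2-\xi}\phi\big)\le\mu^{f(U)}(f(\Gamma))\big(\phi\circ f^{-1}\big)\qquad\text{almost surely.}
\]
The two sides have the same finite mean, because $\crad(f(z),f(U))=|f'(z)|\crad(z,U)$. So they are equal almost surely. Applying this to a countable dense family of test functions proves the theorem.
\end{proof}

\end{document}
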